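\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\diam}{diam}
\begin{document}

\begin{center}
\Large\textbf{Compact ancient curve shortening flows are dense}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{center}
\begin{minipage}{0.85\textwidth}\small
\textsc{Abstract.} Every smooth embedded closed plane curve is shown to be a $C^\infty$ limit of time slices of compact embedded ancient solutions of the curve shortening flow. The solutions can be made to grow arbitrarily fast backward in time, and some of the non-convex ones stay inside a slab.
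\end{minipage}
\end{center}

\section{Introduction}

A solution of the curve shortening flow is called ancient if it is defined for all sufficiently negative times. For a parabolic equation this is a severe restriction, and together with convexity or finite entropy it leaves only a short list of possibilities. What is known about embedded ancient solutions in the plane is summarized below.

\begin{center}\small
\begin{tabular}{|c|c|>{\centering\arraybackslash}m{9.3cm}|}\hline
\textbf{Compact} & \textbf{Convex} & \textbf{Remarks}\\\hline
Yes & Yes & Only shrinking circles and Angenent ovals occur \cite{DHS}.\\\hline
No & Yes & Only lines and Grim Reapers occur \cite{BLT}.\\\hline
No & No & Examples include Yin-Yang and other solitons \cite{Mullins,Halldorsson}, the sine-like solution of \cite{NIW}, and the chains of Grim Reapers of \cite{AY}. These chains are the only solutions of finite entropy in this row \cite{CSSZ}.\\\hline
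Yes & No & A spiral asymptotic to Yin-Yang was constructed by Charyyev \cite{Charyyev} and by Zhang, Olson, Khan and Angenent \cite{ZOKA}. No solution in this row has finite entropy \cite{CSSZ}.\\\hline
\end{tabular}
\end{center}

The spiral appears to be the only example in the literature for the last row. The main result of this paper is that this row contains a solution passing arbitrarily close to any given closed curve. Let $\cS$ be the class of smooth embedded closed curves in the slab $\{|x|<1\}$ on which the coordinate $x$ has exactly two critical points, both non-degenerate.

\begin{maintheorem}
Let $\gamma\subset\R^2$ be a smooth embedded closed curve, let $\cU$ be a neighborhood of $\gamma$ in the $C^\infty$ topology, and let $f:(-\infty,-1]\to\R$ be continuous. There exists a compact embedded ancient solution $\{\Gamma_t\}_{t\le 0}$ of the curve shortening flow such that
\[
\Gamma_0\in\cU\qquad\text{and}\qquad \diam\Gamma_t>f(t)\quad\text{for all }t\le -1.
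\]
If $\gamma\in\cS$, then the solution can be chosen so that $\Gamma_t\in\cS$ for all $t\le0$.
\end{maintheorem}

One cannot ask for $\Gamma_0=\gamma$, since the time slices of an ancient solution are real analytic. In the following consequences, a \emph{finite-parameter family} is a family of compact ancient solutions on $(-\infty,0]$, indexed by an open subset of some $\R^k$, whose time slices depend continuously on the parameter in the Hausdorff distance.

\begin{cor}\label{consequences}\leavevmode
\begin{enumerate}
\item Every slab contains a compact embedded ancient solution which is non-convex for all $t\le0$.
\item For every $m$ there is a compact embedded ancient solution with at least $m$ inflection points at every time $t\le 0$.
\item No countable collection of finite-parameter families contains all compact embedded ancient solutions.
\end{enumerate}
\end{cor}

Thus the existence statement of \cite{Charyyev,ZOKA} is strengthened from one compact non-convex solution to a dense set of them, and the classification of \cite{CSSZ} has no finite-parameter extension to infinite entropy. Unlike \cite{Charyyev,ZOKA}, the Main Theorem does not prescribe a limit as $t\to-\infty$. In particular, the new solutions are not claimed to be asymptotic to Yin-Yang.

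The proof goes as follows. It is first shown that every closed curve can be approximated by curves which have already flowed for a prescribed time $T$. Repeating this with rapidly decreasing errors gives older and older solutions which form a Cauchy sequence.

The approximation rests on the fact that the equation $u_t=(\arctan u_x)_x$ for a graph has flux bounded by $\pi/2$. Suppose that many thin teeth, each of area $\pi T$, are attached to a graph, pointing alternately up and down. Then the flux is saturated, and the underlying graph is frozen while the teeth are consumed. After time $T$ the graph reappears almost unchanged. The same happens if the teeth follow the leaves of any periodic foliation which itself moves by the flow. To find such a foliation adapted to a given closed curve, the construction is applied to foliations: if one foliation can be approximated by foliations which have flowed for time $T$, then so can a foliation transverse to it. Finitely many steps of this kind lead from straight lines to a foliation over which the curve is, approximately, a union of two graphs. These two graphs are then given interlocking teeth.

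In \cite{Charyyev,ZOKA} the old solutions are compared with one model, glued from Yin-Yang and a Grim Reaper, which is known for all negative times. No such model is used here, but several ingredients have precedents. The teeth imitate the solutions of \cite{NIW,AY}, and comparison of enclosed areas is the method of \cite{AY,ZOKA}. Regularity after a waiting time, obtained from the area under a graph, is due to Sobnack and Topping \cite{ST}, with an interior version in \cite{Sobnack}; Lemma \ref{height} is a variant with variable coefficients. Evolving foliations and the straightening of $C^0$-small perturbations were used by Lauer \cite{Lauer}; Lemma \ref{straight} is a version of his straightening lemma. Both lemmas are proved here by two-point maximum principles in the manner of \cite{Huisken,AC}. The final limit is the classical Mittag-Leffler argument. The analogous density question for the Navier--Stokes equations is the Bardos--Tartar conjecture \cite{BT}; see \cite{BaLiTi} for a recent proof.

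\textbf{Organization of the paper.} Section \ref{MF} introduces moving foliations and the coordinates adapted to them. The curves with teeth are constructed in Section \ref{AC}, and Section \ref{B} contains the barrier estimates. Section \ref{MA} states the approximation result (Theorem \ref{approx}), deduces the Main Theorem from it, and then proves it. Two computations are left to the Appendix.

\section{Moving Foliations}\label{MF}

This section fixes the notation and puts the flow into the form of a conservation law with bounded flux.

A \textbf{closed curve} is always smooth and embedded, and $\Phi_t\gamma$ denotes its evolution for time $t$. Parametrized solutions $X(z,t)$ satisfy $X_t=X_{ss}$, where $s$ is arclength. The area of a set $E$ is $|E|$. The Fr\'echet distance between two Jordan curves, in the plane or in a flat torus, is
\[
d(\gamma,\gamma')=\inf_{\mu}\,\sup_{P\in\gamma}\operatorname{dist}(P,\mu(P)),
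\]
where $\mu:\gamma\to\gamma'$ ranges over homeomorphisms.

Besides the avoidance principle, interior parabolic estimates, and smooth dependence on the initial curve, the following results are used.

\begin{itemize}
\item[(F1)] \cite{GH,Gr87,Gr89} A closed curve in the plane or in a flat torus stays embedded, and it either exists for all time or shrinks to a point in finite time. In the plane the enclosed area decreases at the rate $2\pi$, and the curve becomes convex before it shrinks to a point.
\item[(F2)] \cite{Angenent} Let $v\not\equiv0$ solve a linear parabolic equation $v_t=Av_{zz}+Bv_z+Cv$ on the circle, with smooth coefficients. After the initial time the number of zeros of $v$ is finite and non-increasing, and it drops strictly across any time at which $v$ has a multiple zero.
\end{itemize}

Let $\cD$ be the group of smooth diffeomorphisms of $\R^2$ which commute with the translations in $\Z^2$. For $\phi\in\cD$ the map $\phi-\mathrm{id}$ and its derivatives are periodic, hence bounded. The \textbf{vertical foliation} $\cV(\phi)$ has the leaves $\phi(\{x=c\})$, and the \textbf{horizontal foliation} $\cH(\phi)$ has the leaves $\phi(\{y=c\})$. All these leaves descend to non-contractible closed curves in $\R^2/\Z^2$.

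A \textbf{moving vertical foliation} is a family $\cF_t=\cV(\phi_t)$, with $\phi_t\in\cD$ smooth in $t$, such that each curve $\phi_t(\{x=c\})$ moves by the flow. Moving horizontal foliations are defined in the same way. The reflection $(x,y)\mapsto(y,x)$ exchanges the two types.

\begin{lemma}\label{flowfol}
Every vertical or horizontal foliation is the initial value of a moving foliation which exists for all later times.
\end{lemma}

\begin{proof}
Consider $\cV(\phi)$. Let $X(c,\cdot,t)$ be the solution starting from $\phi(c,\cdot)$. By (F1) it exists for all $t\ge0$. It is smooth in $c$, and $X(\cdot,\cdot,t)$ commutes with $\Z^2$ by uniqueness. The normal component $v$ of $X_c$ solves the linearized equation $v_t=v_{ss}+\kappa^2v$, where $\kappa$ is the curvature. It has no zeros initially, so it never has any. Hence $X(\cdot,\cdot,t)$ is a proper local diffeomorphism of $\R^2$, and therefore belongs to $\cD$.
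\end{proof}

\begin{lemma}\label{chart}
Let $T>0$ and let $\cF_t$, $t\in[-T,1]$, be a moving vertical foliation. There is a smooth family of area preserving maps $\Psi_t\in\cD$ such that $\cF_t=\cV(\Psi_t)$ and each curve $\Psi_t(\{x=c\})$ moves by the flow, with the following property. The curves $x\mapsto\Psi_t(x,u(x,t))$ move by the flow if and only if
\begin{equation}\label{law}
u_t=\partial_x\alpha,\qquad \alpha=\arctan(a\,u_x+b),
\end{equation}
where $a=|\partial_y\Psi_t|^2$ and $b=\langle\partial_x\Psi_t,\partial_y\Psi_t\rangle$ are evaluated at $(x,u(x,t))$.
\end{lemma}

The proof is in Section \ref{appchart}. The family $\Psi_t$ is called the \textbf{chart} of $\cF_t$. For the static foliation by vertical lines one takes $\Psi_t=\mathrm{id}$. By periodicity there are constants $a_0>0$ and $b_0\ge 0$, depending only on the chart, such that
\begin{equation}\label{ab}
a\ge a_0,\qquad |b|\le b_0\qquad\text{on }\R^2\times[-T,1].
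\end{equation}

For a parametrized solution $X$, let $\xi$ be the first coordinate of $\Psi_t^{-1}\circ X$. A closed curve is called \textbf{two-sheeted} if $\xi$ has exactly two critical points on it, both non-degenerate.

\begin{lemma}\label{sturm}\leavevmode
\begin{enumerate}
\item For smooth initial data at time $-T$ with an integer period, \eqref{law} has a smooth periodic solution on $[-T,1]$.
\item A two-sheeted closed curve stays two-sheeted under the flow. Along the flow $\max\xi$ is non-increasing and $\min\xi$ is non-decreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
It is shown in Section \ref{appxi} that
\begin{equation}\label{xi}
\xi_t=\xi_{ss}+B\,\xi_s
\end{equation}
with a smooth coefficient $B$. Differentiating in the fixed parameter $z$ gives a linear parabolic equation for $\xi_z$.

(1) If the period is $k$, the image of the initial graph under $\Psi_{-T}$ descends to a non-contractible closed curve in $\R^2/(k\Z\times\Z)$. By (F1) it flows for all time. The periodic function $\xi_z$ stays positive by the maximum principle, so the curve remains a graph in the chart.

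(2) On a closed curve $\xi_z$ has at least two zeros, and for a short time it has exactly two. By (F2) it always has exactly two, and they are simple. The last assertion is the maximum principle for \eqref{xi}.
\end{proof}

In particular, the flow preserves the class $\cS$.

\section{Admissible Curves}\label{AC}

In this section the initial curves are constructed. Fix $T>0$ and a moving vertical foliation $\cF_t$, $t\in[-T,1]$, with chart $\Psi_t$. Periodic functions are assumed to have an integer period.

For $0<\epsilon\le1$, an \textbf{$\epsilon$-comb} is a smooth periodic function $\sigma:\R\to[-1,1]$ which takes both values $1$ and $-1$ in every closed interval of length $\epsilon$. Given a smooth periodic function $g$, the \textbf{admissible graph} with base $g$ and comb $\sigma$ is the solution of \eqref{law} on $[-T,1]$ with
\begin{equation}\label{adm}
u(x,-T)=g(x)+\frac{\pi T}{2}\,\sigma'(x).
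\end{equation}

\subsection{Admissible foliations}\label{admfol}
Let $\cG=\cH(\phi)$ be transverse to $\cF_0$. The first component $\psi^1$ of $\psi=\Psi_0^{-1}\circ\phi$ satisfies $\partial_x\psi^1\neq0$ and $\psi^1(x+1,c)=\psi^1(x,c)+1$. Therefore the leaves of $\cG$ can be written as $x\mapsto\Psi_0(x,g(x,c))$, where $(x,c)\mapsto(x,g(x,c))$ belongs to $\cD$.

Let $1/\epsilon$ be a positive integer and let $\sigma(x)=\cos(2\pi x/\epsilon)$. The map
\[
(x,c)\longmapsto\Psi_{-T}\Big(x,\;g(x,c)+\frac{\pi T}{2}\,\sigma'(x)\Big)
\]
belongs to $\cD$ and defines a horizontal foliation. Let $\cG^\epsilon_t$, $t\ge-T$, be its evolution, given by Lemma \ref{flowfol}. For $t\le1$ the leaves of $\cG^\epsilon_t$ are, in the chart, the admissible graphs with bases $g(\cdot,c)$ and comb $\sigma$.

\subsection{Admissible closed curves}\label{admcurve}
A \textbf{lens} for a foliation is a Jordan curve formed by two smooth compact arcs with common endpoints, each transverse to the foliation at all of its points. If $\beta$ is a lens for $\cF_0$, then the chart coordinate $x$ has non-zero derivative along both arcs. Hence $\beta=\Psi_0(\partial E)$, where
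\[
E=\{p\le x\le q,\ g^-(x)\le y\le g^+(x)\},
\]
the functions $g^\pm$ are smooth on $[p,q]$, they agree at $p$ and $q$, and $g^-<g^+$ on $(p,q)$. Extend $g^\pm$ to smooth periodic functions. For a large integer $N$, a closed curve $\Gamma^N_{-T}$ is constructed as follows.

\begin{enumerate}
\item Put $\ell=(q-p)/N$, $\epsilon=10\ell$ and $x_k=p+k\ell$. Prescribe
\[
\sigma^\pm(x_0)=\mp1,\qquad \sigma^\pm(x_k)=(-1)^k\quad(0<k<N),\qquad\sigma^\pm(x_N)=\pm1 .
\]

\item Fix a smooth non-decreasing function $S:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Define $\sigma^\pm$ on $[p,q]$ by
\[
\sigma^\pm(x_k+\ell z)=(1-S(z))\,\sigma^\pm(x_k)+S(z)\,\sigma^\pm(x_{k+1}),\qquad 0\le z\le1.
\]
Extend these functions to $\epsilon$-combs, with an integer period larger than $q-p+1$, by letting them oscillate between $-1$ and $1$ on the scale $\ell$ over the rest of the period. The difference $\sigma^+-\sigma^-$ is non-decreasing on $[p,q]$. It rises from $-2$ to $0$ on the first subinterval, and from $0$ to $2$ on the last one.

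\item Let $u^\pm$ be the admissible graphs with bases $g^\pm$ and combs $\sigma^\pm$. By (2) and \eqref{adm}, $u^-(\cdot,-T)<u^+(\cdot,-T)$ on $(p,q)$. The region
\[
D=\{p<x<q,\ u^-(x,-T)<y<u^+(x,-T)\}
\]
has area $|E|+2\pi T$, and its part over $(p,p+\ell)$ has area at least $\pi T$.

\item The map $(x,z)\mapsto\big(x,(1-z)u^-(x,-T)+zu^+(x,-T)\big)$ is a diffeomorphism from the rectangle $(p,q)\times(0,1)$ onto $D$. Exhaust the rectangle by smooth convex domains with positively curved boundary. Choose one whose image $D_{-T}\subset D$ satisfies $|D\setminus D_{-T}|\le\epsilon$, and put $\Gamma^N_{-T}=\Psi_{-T}(\partial D_{-T})$.
\end{enumerate}

The curve $\Gamma^N_{-T}$ is two-sheeted, because the map in (4) preserves $x$. Its evolution is denoted by $\Gamma^N_t$. By (3) the vertical extent of $D_{-T}$ is at least $(\pi T-\epsilon)/\ell$. Since $\Psi_{-T}-\mathrm{id}$ is bounded,
\begin{equation}\label{long}
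\diam\Gamma^N_{-T}\to\infty\qquad\text{as }N\to\infty.
\end{equation}

\section{Barriers}\label{B}

The estimates of this section show that an admissible graph returns to its base, first weakly, then uniformly, and finally in $C^1$. The chart is the one fixed in Section \ref{AC}.

Let $u$ solve \eqref{law} on a rectangle in the $(x,t)$-plane, and let $g=g(x)$ be smooth with $|g'|\le M$. A \textbf{potential} of $u-g$ is a function $V$ with
\[
V_x=u-g,\qquad V_t=\alpha .
\]
It exists by \eqref{law} and is unique up to a constant. Put
\[
K=M+\frac{b_0+1}{a_0}.
\]
If $m\ge1$ and $V_{xx}\ge Km$, then $u_x\ge(b_0+1)m/a_0$, so $au_x+b\ge m$ by \eqref{ab}. The same holds with the signs reversed. Thus
\begin{equation}\label{flux}
|V_t|<\frac\pi2,\qquad\text{and}\qquad \pm V_{xx}\ge Km\ \Longrightarrow\ \pm V_t\ge\arctan m\quad(m\ge1).
\end{equation}
These properties are shared by $-V$, and nothing else about the equation is used in the next two lemmas.

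\begin{lemma}\label{freeze}
Let $u$ be an admissible graph with base $g$ and $\epsilon$-comb $\sigma$. The potential of $u-g$ with $V(\cdot,-T)=\frac{\pi T}{2}\sigma$ satisfies $|V(\cdot,0)|\le(T+K)\epsilon$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the upper bound. Given $x_0$, choose $x_1\in[x_0-\epsilon,x_0]$ and $x_2\in[x_0,x_0+\epsilon]$ with $\sigma(x_1)=\sigma(x_2)=-1$. On $[x_1,x_2]\times[-T,0]$ consider the barrier
\[
W(x,t)=-\frac\pi2t+\epsilon(t+T)+\frac{K}{2\epsilon}(x-x_1)(x_2-x)\ \ge 0.
\]
At $t=-T$ one has $V\le\pi T/2\le W$. On the two sides, the bound on $V_t$ gives
\[
V(x_i,t)\le-\frac{\pi T}2+\frac\pi2(t+T)=\frac\pi2 t\le0\le W(x_i,t).
\]
If $V-W$ had a positive maximum, then at that point $V_t\ge W_t$ and $V_{xx}\le-K/\epsilon$. By \eqref{flux} the second inequality implies $V_t\le-\arctan(1/\epsilon)<-\pi/2+\epsilon=W_t$, a contradiction. Hence $V(x_0,0)\le W(x_0,0)\le T\epsilon+K\epsilon/2$.
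\end{proof}

\begin{lemma}\label{height}
Let $\delta>0$ and $r=\sqrt{10\delta/K}$. Suppose that a smooth function $V$ satisfies \eqref{flux} on $[x_0-2r,x_0+2r]\times[t_0,t_0+\delta]$, and that $|V(\cdot,t_0)|\le\delta/2$. Then
\[
|V_x(x_0,t_0+\delta)|\le7\sqrt{K\delta}.
\]
\end{lemma}

\begin{proof}
Take $t_0=0$. Since $|V_t|<\pi/2$, the oscillation of $V$ is at most $(1+\pi)\delta<5\delta$. On the set $|x-x_0|\le r$, $0\le x'-x\le r$, $0\le t\le\delta$, consider
\[
Z=V(x',t)-V(x,t)-(\delta-t)-2Kr(x'-x)+K(x'-x)^2-\frac K2(x-x_0)^2 .
\]
The sum of the two terms containing $x'-x$ is non-positive. So $Z\le0$ when $t=0$ and when $x'=x$. Since $Kr^2=10\delta$, also $Z\le0$ when $x'-x=r$ and when $|x-x_0|=r$.

At a positive maximum of $Z$ one would therefore have $Z_t\ge0$, $Z_{x'x'}\le0$ and $Z_{xx}\le0$. The last two inequalities say that $V_{xx}(x',t)\le-2K$ and $V_{xx}(x,t)\ge K$. Then \eqref{flux} with $m=1$ gives $Z_t\le-\frac\pi4-\frac\pi4+1<0$, a contradiction. Hence $Z\le0$.

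Put $t=\delta$ and $x=x_0$, and let $x'\downarrow x_0$. This gives $V_x(x_0,\delta)\le2Kr<7\sqrt{K\delta}$. The same argument applies to $-V$.
\end{proof}

Lemma \ref{freeze}, followed by Lemma \ref{height} with $t_0=0$ and $\delta=t$, shows that every admissible graph satisfies
\begin{equation}\label{return}
\sup_x|u(x,t)-g(x)|\le7\sqrt{Kt}\qquad\text{for }\ 2(T+K)\epsilon\le t\le1 .
\end{equation}

The next lemma does not involve the chart.

\begin{lemma}\label{straight}
Let $\gamma$ be a closed curve in the plane or in a flat torus, and let $L\ge1$. There are $C=C(\gamma)$ and $\tau_0=\tau_0(\gamma,L)>0$ with the following property. If $0<\tau\le\tau_0$ and $\Gamma$ is a closed curve with $d(\Gamma,\gamma)<\tau^2$, then $\Phi_\tau\Gamma$ exists and is the normal graph over $\gamma$ of a function $h$ with
\[
|h|\le C\tau,\qquad |h'|\le1/L .
\]
The constants can be chosen uniformly for $\gamma$ in a compact smooth family.
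\end{lemma}

\begin{proof}
Let $h$ be the signed distance to $\gamma$, and let $\zeta$ be the arclength coordinate of the nearest point of $\gamma$. Choose $h_0$ so that these are smooth coordinates on the tube $\{|h|\le h_0\}$ and $|\kappa_\gamma h|\le1/2$ there. The metric is $(1-\kappa_\gamma h)^2d\zeta^2+dh^2$, so $|\nabla\zeta|\le2$. Let $C_0$ bound the Hessians of $\zeta$ and $h$ on the tube. All constants below depend only on $h_0$, $C_0$ and $L$, which gives the uniformity.

Write $\Box=\partial_t-\partial_s^2$. Along a solution in the tube, $|\Box\zeta|\le C_0$ and $|\Box h|\le C_0$. Put $C=C_0+1$. If $\tau_0$ is small, the maximum principle gives
\[
|h|\le\tau^2+C_0t\le C\tau<h_0\qquad\text{on }\Phi_t\Gamma,\quad t\le\tau.
\]
The solution is homotopic to $\gamma$ within the tube, so it cannot shrink to a point. By (F1) it exists on $[0,\tau]$.

Parametrize the solution by $z\in\R$, with period $1$, and lift $\zeta$ to a real function $\zeta(z,t)$. For a suitable orientation, $\zeta(z+1,t)-\zeta(z,t)$ is the length of $\gamma$. The assumption on $d(\Gamma,\gamma)$ shows that $\zeta(\cdot,0)$ is within $2\tau^2$ of an increasing function. Hence
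\[
\zeta(z',0)-\zeta(z,0)\ge-4\tau^2\qquad\text{for }z\le z'.
\]
Let $\lambda=3L^2(1+2C_0+4LC_0)$ and $\varphi(v)=\pm Lv+\lambda v^2$, with either sign. Take $\tau_0$ so small that $|\varphi'(v)|\le2L$ for $|v|\le2C\tau_0$, and $(4+4L)\tau_0\le1$. For $z\le z'$ and $0\le t\le\tau$ put
\[
Z=\zeta(z',t)-\zeta(z,t)-\varphi\big(h(z',t)-h(z,t)\big)+\tau-t .
\]
At $t=0$ one has $Z\ge\tau-4\tau^2-4L\tau^2\ge0$, and $Z\ge0$ when $z=z'$. Moreover $Z$ is invariant under $(z,z')\mapsto(z+1,z'+1)$ and tends to $+\infty$ as $z'-z\to\infty$.

If $Z$ is negative somewhere, it therefore attains its minimum at a point with $z<z'$ and $t>0$. There $\zeta_s=\varphi'h_s$ at both $z$ and $z'$, so at both of them
\[
1=(1-\kappa_\gamma h)^2\zeta_s^2+h_s^2\le10L^2h_s^2 .
\]
Consequently, at the minimum,
\begin{align*}
0&\ge(\partial_t-\partial_s^2-\partial_{s'}^2)Z\\
&=\Box\zeta(z')-\Box\zeta(z)-\varphi'\cdot\big(\Box h(z')-\Box h(z)\big)+2\lambda\big(h_s(z)^2+h_s(z')^2\big)-1\\
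&\ge-2C_0-4LC_0+\frac{2\lambda}{5L^2}-1>0 .
\end{align*}
This contradiction shows that $Z\ge0$. Put $t=\tau$ and let $z'\downarrow z$, using both signs in $\varphi$. It follows that $\zeta_s\ge L|h_s|$. In particular $\zeta_s>0$, and $\Phi_\tau\Gamma$ is a normal graph with slope at most $1/L$.
\end{proof}

\begin{cor}\label{continuity}
For every closed plane curve $\gamma$ there is $\tau_0>0$ such that, if $\Gamma^n$ are closed curves with $d(\Gamma^n,\gamma)\to0$, then $\Phi_\tau\Gamma^n\to\Phi_\tau\gamma$ in $C^\infty$ for each $\tau\in(0,\tau_0]$.
\end{cor}

\begin{proof}
Apply Lemma \ref{straight} with $L=1$ at every time $t\in[\tau/2,\tau]$. For large $n$ the curves $\Phi_t\Gamma^n$ are normal graphs of functions $h^n$ with $|h^n|\le h_0$ and $|h^n_\zeta|\le1$. Under these bounds the quasilinear equation for $h^n$ is uniformly parabolic. So all derivatives of $h^n(\cdot,\tau)$ are bounded independently of $n$.

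The curve $\Gamma^n$ lies between two parallel curves $\{h=\pm\eta_n\}$ with $\eta_n\to0$, and their evolutions converge to that of $\gamma$. By the avoidance principle $h^n(\cdot,\tau)$ converges uniformly, and hence smoothly, to the function representing $\Phi_\tau\gamma$.
\end{proof}

\section{The Main Argument}\label{MA}

The Main Theorem is a consequence of the following statement about a finite time interval.

\begin{theo}\label{approx}
Let $\gamma$ be a closed plane curve, let $\cU$ be a $C^\infty$ neighborhood of $\gamma$, and let $T,R>0$. There exist a closed plane curve $\Gamma$ and a time $T'\in[T,2T]$ such that
\[
\Phi_{T'}\Gamma\in\cU\qquad\text{and}\qquad\diam\Gamma>R .
\]
If $\gamma\in\cS$, then $\Gamma$ can be chosen in $\cS$.
\end{theo}

\begin{proof}[\textbf{Proof of the Main Theorem}]
Put $t_0=0$, and let $X^0(\cdot,0):S^1\to\R^2$ parametrize $\gamma$. Choose $k\ge2$ and $r_0>0$ so that every smooth map within $2r_0$ of $X^0(\cdot,0)$ in $C^k$ is an embedding with image in $\cU$. For $n\ge1$ put $R_n=1+\max_{[-n-1,-1]}|f|$.

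Times $t_n$, numbers $r_n>0$ and embedded solutions $X^n:S^1\times[t_n,0]\to\R^2$ will be chosen by induction. Write $\|\cdot\|_n$ for the $C^{k+n}$ norm on $S^1\times[t_n,0]$; for $n=0$ this is the $C^k(S^1)$ norm at time $0$.

Suppose that $X^n$ and $r_n$ are given. By continuous dependence, every closed curve in some neighborhood $\cU_n$ of $X^n(S^1,t_n)$ has a parametrization whose evolution, started at time $t_n$, exists up to time $0$ and is within $r_n$ of $X^n$ in $\|\cdot\|_n$. Apply Theorem \ref{approx} to the curve $X^n(S^1,t_n)$, with $\cU_n$, $T=1/2$ and $R=R_{n+1}$. This gives a time $t_{n+1}\in[t_n-1,t_n-\frac12]$ and, after a reparametrization independent of time, a solution $X^{n+1}$ on $[t_{n+1},0]$ with
\[
\|X^{n+1}-X^n\|_n\le r_n,\qquad\diam X^{n+1}(S^1,t_{n+1})>R_{n+1}.
\]
If $\gamma\in\cS$, the curve $X^{n+1}(S^1,t_{n+1})$ is chosen in $\cS$.

Now take $r_{n+1}\le r_n/2$ so small that every smooth map within $2r_{n+1}$ of $X^{n+1}$ in $\|\cdot\|_{n+1}$ consists of embeddings, and has at time $t_{n+1}$ an image of diameter greater than $R_{n+1}$. If $\gamma\in\cS$, require also that this image lies in $\cS$. All these conditions are open in $C^2$. This completes the induction.

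Since $t_n\to-\infty$ and $\sum_{m\ge n}r_m\le2r_n$, the maps $X^n$ converge smoothly on compact sets to a map $X:S^1\times(-\infty,0]\to\R^2$ with $\|X-X^n\|_n\le2r_n$ for all $n$. So $\Gamma_t=X(S^1,t)$ is a compact embedded ancient solution, and $\Gamma_0\in\cU$.

If $t\le-1$, then $t_{n+1}<t\le t_n$ for some $n\ge1$, and $t\in[-n-1,-1]$. The diameter is non-increasing under the flow, so
\[
\diam\Gamma_t\ge\diam\Gamma_{t_n}>R_n>f(t).
\]
If $\gamma\in\cS$, then $\Gamma_{t_n}\in\cS$ for all $n\ge1$, and Lemma \ref{sturm} gives $\Gamma_t\in\cS$ for all $t\le0$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{consequences}}]
(1) By scaling and a rigid motion it suffices to consider the slab $\{|x|<1\}$. Take a non-convex $\gamma\in\cS$ and a neighborhood $\cU$ consisting of non-convex curves. Since the flow preserves convexity, no $\Gamma_t$ with $t\le0$ is convex.

(2) Take $\gamma$ whose curvature changes sign at least $m$ times, and $\cU$ so small that the same holds for all its members. Apply (F2) to $\kappa_t=\kappa_{ss}+\kappa^3$.

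(3) The parameter sets of the families are covered by countably many compact sets $Q_1,Q_2,\dots$. Let $d_n$ be the largest diameter at time $-n$ of a solution indexed by $Q_n$. Choose a continuous $f$ with $f(-n)=d_n$ for all $n$. The resulting solution is not indexed by any $Q_n$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{approx}}]
Fix $T>0$. Call a vertical or horizontal foliation $\cG$ \textbf{attainable} if for every $\eta>0$ there is a moving foliation $\cG_t$, $t\in[-T,1]$, of the same type, such that at every point the leaves of $\cG_0$ and $\cG$ make an angle less than $\eta$. The foliation $\cV(\mathrm{id})$ is static, hence attainable.

\textbf{Step 1$^\circ$.} \emph{If a vertical foliation and a horizontal foliation are transverse and one of them is attainable, then so is the other.}

By reflection, assume that the vertical one is attainable, and call the horizontal one $\cG$. By periodicity the angle between them has a positive lower bound. So there is a moving vertical foliation $\cF_t$, $t\in[-T,1]$, with $\cF_0$ transverse to $\cG$. Fix $\cF_t$ and its chart, and let $\cG^\epsilon_t$ be as in Section \ref{admfol}. The constant $K$, computed with $M=\sup|g_x|$, is independent of $\epsilon$ and of the leaf.

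Regard all leaves as closed curves in $\R^2/\Z^2$. The leaves of $\cG$ form a compact smooth family. Given $L\ge1$, fix $\tau\le1/L$ for which Lemma \ref{straight} applies to all of them.

Put $\delta=2(T+K)\epsilon$. By \eqref{return} and the smoothness of $\Psi_t$, each leaf of $\cG^\epsilon_\delta$ is at Fr\'echet distance $O(\sqrt\epsilon)$ from the corresponding leaf of $\cG$, uniformly over the leaves. For small $\epsilon$ this distance is less than $\tau^2$. Then each leaf of $\cG^\epsilon_{\delta+\tau}$ is a normal graph over a leaf of $\cG$, with height at most $C/L$ and slope at most $1/L$.

The tangent line field of $\cG$ is uniformly continuous. So for large $L$ the angle between $\cG^\epsilon_{\delta+\tau}$ and $\cG$ is everywhere less than $\eta$. The moving foliation $t\mapsto\cG^\epsilon_{t+\delta+\tau}$, $t\in[-T,1]$, shows that $\cG$ is attainable.

\textbf{Step 2$^\circ$.} \emph{Let $\gamma$ be a closed curve in the square $(0,1)^2$, or a curve in $\cS$. For every $\eta>0$ there are a moving vertical foliation $\cF_t$, $t\in[-T,1]$, and a lens $\beta$ for $\cF_0$ with $d(\beta,\gamma)<\eta$. If $\gamma\in\cS$, one can take $\Psi_t=\mathrm{id}$ and $\beta\subset\{|x|<1\}$.}

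A curve in $\cS$ is the union of the graphs of two continuous functions on an interval $[p,q]\subset(-1,1)$, which agree at the endpoints and are strictly ordered in between. Their Bernstein polynomials on $[p,q]$ have the same properties and converge uniformly. The graphs of these polynomials form the required lenses for $\cV(\mathrm{id})$.

Now let $\gamma\subset(0,1)^2$. Under the flow $\gamma$ stays in the square and becomes convex. So it is isotopic within the square to a round circle $\gamma_0$. The isotopy extension theorem, followed by periodic extension, gives a smooth path $\phi_r\in\cD$, $0\le r\le1$, with $\phi_0=\mathrm{id}$ and $\phi_1(\gamma_0)=\gamma$.

The foliations $\cV(\phi_r)$ and $\cH(\phi_r)$ are transverse for each $r$. By compactness there is $\rho>0$ such that $\cV(\phi_r)$ is transverse to $\cH(\phi_{r'})$ whenever $|r-r'|\le\rho$. For such $r$ and $r'$, Step 1$^\circ$ gives
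\[
\cV(\phi_r)\text{ attainable}\ \Longrightarrow\ \cH(\phi_{r'})\text{ attainable}\ \Longrightarrow\ \cV(\phi_{r'})\text{ attainable}.
\]
After finitely many steps it follows that $\cV(\phi_1)$ is attainable.

Since $\gamma_0\in\cS$, there is a lens $\beta_0$ for $\cV(\mathrm{id})$ so close to $\gamma_0$ that $\beta=\phi_1(\beta_0)$ satisfies $d(\beta,\gamma)<\eta$. This is a lens for $\cV(\phi_1)$. Its two arcs are compact, so it is also a lens for every foliation making a sufficiently small angle with $\cV(\phi_1)$. Attainability now provides $\cF_t$.

\textbf{Step 3$^\circ$.} \emph{Let $\beta$ be a lens for $\cF_0$, and let $\Gamma^N_t$ be the solutions of Section \ref{admcurve}. There are positive times $t_2=t_2(N)\to0$ such that $d(\Gamma^N_{t_2},\beta)\to0$ as $N\to\infty$.}

The notation of Section \ref{admcurve} is used, and $K$ is computed with $M=\max|(g^\pm)'|$. The constants $K$, $C_1$, $C_2$, $t_*$, $t_\rho$ below are independent of $N$.

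Let $D_t$ be the region enclosed by $\Psi_t^{-1}(\Gamma^N_t)$. The chart preserves area and $|D_{-T}|\ge|E|+2\pi T-\epsilon$, so (F1) gives
\begin{equation}\label{area}
|D_t|\ge|E|-\epsilon-2\pi t .
\end{equation}
In particular, for large $N$ the solution exists up to a fixed time $t_*\in(0,1]$. By Lemma \ref{sturm},
\[
D_t=\{p(t)<x<q(t),\ w^-(x,t)<y<w^+(x,t)\},\qquad p<p(t)<q(t)<q,
\]
where $w^\pm$ are smooth solutions of \eqref{law}. The avoidance principle gives $u^-<w^-<w^+<u^+$ on $(p(t),q(t))$.

Put $t_1=2(T+K)\epsilon$. For $t_1\le t\le t_*$, estimate \eqref{return} shows that $D_t$ is contained in
\[
E_t=\big\{p\le x\le q,\ \ g^-(x)-7\sqrt{Kt}\le y\le g^+(x)+7\sqrt{Kt}\big\}.
\]
By \eqref{area} it almost fills this set:
\begin{equation}\label{deficit}
|E_t\setminus D_t|\le14(q-p)\sqrt{Kt}+\epsilon+2\pi t\le C_1\sqrt t .
\end{equation}

Fix $\rho\in(0,(q-p)/4)$ and let $I=[p+\rho,q-\rho]$. The sets $E\cap\{x<p+\rho\}$ and $E\cap\{x>q-\rho\}$ have positive area. So by \eqref{deficit} there is $t_\rho\in(0,t_*]$ such that $I\subset(p(t),q(t))$ whenever $t_1\le t\le t_\rho$. Take $N$ so large that $t_1<t_\rho$. The inclusion $D_{t_1}\subset E_{t_1}$ and \eqref{deficit} give
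\[
\int_I|w^\pm(x,t_1)-g^\pm(x)|\,dx\le|E_{t_1}\setminus D_{t_1}|+7(q-p)\sqrt{Kt_1}\le C_2\sqrt{t_1},
\]
where $C_2$ is also independent of $\rho$.

Put $\delta=2C_2\sqrt{t_1}$ and $t_2=t_1+\delta$. Both tend to $0$ as $N\to\infty$. The potentials of $w^\pm-g^\pm$ on $I\times[t_1,t_\rho]$ which vanish at $(p+\rho,t_1)$ are bounded by $\delta/2$ at time $t_1$. For large $N$, Lemma \ref{height} therefore applies at every point of $[p+2\rho,q-2\rho]$, and
\[
|w^\pm(x,t_2)-g^\pm(x)|\le7\sqrt{K\delta}\qquad\text{for }p+2\rho\le x\le q-2\rho .
\]

Match these two arcs of $\partial D_{t_2}$ with the corresponding arcs of $\partial E$ by vertical projection. On each of the two curves there remains one arc in $E_{t_2}\cap\{x\le p+2\rho\}$ and one arc in $E_{t_2}\cap\{x\ge q-2\rho\}$. Match these by any homeomorphisms compatible with the endpoints. Since $g^+=g^-$ at $p$ and $q$, each of the two sets has diameter at most $2\rho(1+2M)+14\sqrt{Kt_2}$. Hence
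\[
\limsup_{N\to\infty}d(\partial D_{t_2},\partial E)\le2\rho(1+2M).
\]
The number $\rho$ is arbitrary and $t_2$ does not depend on it, so the limit is zero. Finally, $\Psi_{t_2}\to\Psi_0$ uniformly and $\Psi_0$ is Lipschitz. This proves Step 3$^\circ$.

\textbf{Step 4$^\circ$.} \emph{Conclusion.} The first assertion of the theorem is invariant under translations and parabolic rescaling, and $T$ and $R$ are arbitrary. So it may be assumed that $\gamma\subset(0,1)^2$ or $\gamma\in\cS$, and that $\cU$ is open.

Choose $\tau\in(0,T/2)$ so small that $\Phi_\tau\gamma\in\cU$ and Corollary \ref{continuity} applies. Then there is $\eta>0$ such that $\Phi_\tau\Gamma'\in\cU$ for every closed curve $\Gamma'$ with $d(\Gamma',\gamma)<2\eta$. Take $\cF_t$ and $\beta$ from Step 2$^\circ$. By Step 3$^\circ$ and \eqref{long}, for large $N$,
\[
t_2<T/2,\qquad d(\Gamma^N_{t_2},\gamma)<2\eta,\qquad\diam\Gamma^N_{-T}>R .
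\]
The curve $\Gamma=\Gamma^N_{-T}$ and the time $T'=T+t_2+\tau$ have the required properties. If $\gamma\in\cS$, then $\Psi_t=\mathrm{id}$, and $\Gamma$ is a two-sheeted curve over a subinterval of $(-1,1)$. So $\Gamma\in\cS$.
\end{proof}

\section{Appendix}

\subsection{The chart}\label{appchart}
Lemma \ref{chart} is proved here. Write $\cF_0=\cV(\phi)$, and let $j$ be the Jacobian determinant of $\phi$. It is positive and periodic, with mean value $1$. Put
\[
\bar\jmath(x)=\int_0^1j(x,y)\,dy,\qquad
\chi(x,y)=\Big(\int_0^x\bar\jmath(x')\,dx',\ \frac1{\bar\jmath(x)}\int_0^yj(x,y')\,dy'\Big).
\]
Then $\chi\in\cD$ has Jacobian $j$ and maps vertical lines to vertical lines. So $\Psi_0=\phi\circ\chi^{-1}$ preserves area, and $\cV(\Psi_0)=\cF_0$.

Orient the leaves of $\cF_t$ upward, and let $e=(\cos\theta,\sin\theta)$ be their unit tangent field. Here $\theta$ is a smooth real function on $\R^2\times[-T,1]$ with periodic gradient. Let $J$ be the rotation by $\pi/2$, and define $\Psi_t$ on $[-T,1]$ by
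\[
\partial_t\Psi_t=(J\nabla\theta)\circ\Psi_t .
\]
The field $J\nabla\theta$ is periodic and divergence free, so $\Psi_t\in\cD$ preserves area. Its component along the normal $Je$ is $\langle\nabla\theta,e\rangle$, which is the curvature of the leaf. Hence $\Psi_t(\{x=c\})$ is a leaf of $\cF_t$ and moves by the flow. (This is the one-dimensional case of the familiar fact that Lagrangian mean curvature flow is generated by the Lagrangian angle.)

Now let $Y(x,t)=\Psi_t(x,u(x,t))$, and let $\vartheta$ be the tangent angle of $Y$. These curves move by the flow exactly when $\det(Y_x,Y_t)=\vartheta_x$. One has
\[
Y_x=\partial_x\Psi_t+u_x\,\partial_y\Psi_t,\qquad Y_t=J\nabla\theta+u_t\,\partial_y\Psi_t,\qquad\det(Y_x,\partial_y\Psi_t)=1 .
\]
Therefore $\det(Y_x,Y_t)=\partial_x(\theta\circ Y)+u_t$, and the equation becomes
\[
u_t=\partial_x(\vartheta-\theta\circ Y).
\]
The angle $\theta\circ Y-\vartheta$ from $Y_x$ to $\partial_y\Psi_t$ may be taken in $(0,\pi)$. Its cotangent is
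\[
\frac{\langle Y_x,\partial_y\Psi_t\rangle}{\det(Y_x,\partial_y\Psi_t)}=au_x+b .
\]
So $\vartheta-\theta\circ Y=\arctan(au_x+b)-\pi/2$, which gives \eqref{law}.

\subsection{The equation for $\xi$}\label{appxi}
Let $F(\cdot,t)$ be the first component of $\Psi_t^{-1}$, so that $\xi=F(X,t)$. The level sets of $F$ move by the flow, which means that $F_t=\nabla^2F(e,e)$. Since $X_t=X_{ss}$,
\[
\xi_t-\xi_{ss}=\nabla^2F(e,e)-\nabla^2F(X_s,X_s).
\]
Put $n=\nabla F/|\nabla F|$ and write $X_s=\mu e+\nu n$. Then $\mu^2+\nu^2=1$ and $\nu=\xi_s/|\nabla F|$. The right-hand side equals
\[
\frac{\xi_s}{|\nabla F|}\Big(\nu\,\nabla^2F(e,e)-2\mu\,\nabla^2F(e,n)-\nu\,\nabla^2F(n,n)\Big),
\]
and this is \eqref{xi}.

\end{document}
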